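# Lipschitz geometry of a complex surface and Zariski equisingularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the outer Lipschitz geometry of a reduced surface germ in $\mathbf C^3$, with arbitrary singularities, determines the topological type of its generic discriminant. It follows that for families of such surfaces, constant Lipschitz geometry, bi-Lipschitz triviality and generic Zariski equisingularity are equivalent. This equivalence had been obtained only for isolated singularities. We also answer Question 4 of Pham and Teissier in the negative: an equisaturated family need not be equisaturated relative to any generic parametrization.

## Introduction

For a plane curve, the Lipschitz geometry and the equisingularity class carry the same information ([PT69], [NP14]). Pham and Teissier end [PT69] by asking for a good notion of equisingularity in higher codimension. They compare two kinds of conditions: equisaturation, which gives Lipschitz triviality, and Zariski's conditions on the discriminant of a generic projection.

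The first case beyond curves is that of surfaces in $\mathbf C^3$. For isolated singularities, Neumann and Pichon [NP12] obtained the equivalence of Lipschitz and Zariski equisingularity, which Mostowski had conjectured. Parusiński and Păunescu [PP23] proved that Zariski equisingularity implies bi-Lipschitz triviality without any hypothesis on the singular locus. We prove the converse in the same generality. This includes the surfaces of interest in saturation theory, since a normal surface is its own saturation.

We first describe a surface inside infinitesimal balls (Section 1) and locate the critical curve of a generic projection in these balls (Section 2). In Section 3 we prove that **the outer Lipschitz type of any reduced surface germ in $\mathbf C^3$ determines the topological type of its generic discriminant**. The homeomorphisms need be neither subanalytic nor defined on the ambient space. Section 4 deduces the equivalence for families, and shows that it fails for generic hypersurface projections of surfaces in $\mathbf C^4$. Finally, Section 5 answers Question 4 of [PT69]. The discriminant of an equisaturated family of surfaces is topologically trivial, but it can fail to be analytically trivial for every projection.

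All these results concern surfaces; we do not settle their analogues in higher dimension.

The idea of recovering contact exponents from small balls comes from [NP12] and [NP14]. Taking limits of rescaled bi-Lipschitz maps goes back to Sampaio [Sam16], and the language of infinitesimal balls is close to that of Halupczok [Hal14]. The fact that a generic projection preserves the contacts of its own polar curve is due to Briançon and Henry [BH80] and Teissier [Tei82]; we obtain it again along the way. Unlike [NP12], we use neither resolution graphs nor the classification of inner metrics.

## Preliminaries

**(Infinitesimal balls and their reductions)**

### Conventions

Let $(X,0)\subset(\mathbf C^3,0)$ be a surface germ with reduced equation $f$, multiplicity $m\ge2$ and tangent cone $C_0X$. "Lipschitz" always refers to the outer metric. For a direction $v$, put
$$\Gamma_v=\{f=\partial_vf=0\}.$$
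If $v\notin C_0X$, this is a curve, the union of the singular locus and the polar curve. Its image $\Delta$ under the projection along $v$ is the zero set of the discriminant $D$ of this projection.

A curve germ with no tangent line in $\{x=0\}$ is described by finitely many Puiseux series $x\mapsto(x,p(x))$ of order $\ge1$. We call them its *determinations*. The *contact* of two determinations is the order of their difference.

We work in an ultrapower of $\mathbf C$, and keep the same names for the extensions of sets and maps. We write $\operatorname{st}$ for the standard part and $o(1)$ for an infinitesimal. A *scale* is a positive infinitesimal. We write $r\prec s$ if $r/s$ is infinitesimal, $r\lesssim s$ if it is bounded, and $r\approx s$ if $r\lesssim s\lesssim r$. The class of $r$ modulo $\approx$ is its *order of magnitude*. For an infinitesimal point $a$ and a scale $r$, the *closed* and *open balls* are
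$$B(a,r)=\{p:|p-a|\lesssim r\},\qquad b(a,r)=\{p:|p-a|\prec r\}.$$
Any point of a ball is a centre of it.

### 0.1 Reduction of a ball

Let $h\ne0$ be a convergent series of order $k$. At an infinitesimal point $a$, some Taylor coefficient of degree $k$ is not infinitesimal, so the terms of degree $>k$ in $h(a+ru)$ are negligible. Dividing by the largest coefficient $\kappa$ gives
$$h(a+ru)=\kappa\,(\bar h(u)+o(1))\qquad(u\text{ bounded}),\tag{1}$$
where $\bar h$ is a non-zero polynomial of degree $\le k$.

For $a\in X$, the *reduction* of $B(a,r)$ is
$$Y(a,r)=\{\operatorname{st}((p-a)/r):p\in X\cap B(a,r)\}.$$
By Hurwitz's theorem it is the surface $\{\bar f=0\}$, taken with its reduced structure. For instance $Y(0,r)=C_0X$. To a point $u\in Y(a,r)$ we attach the open ball $b_u=b(a+ru,r)$.

### 0.2 Traces of curves

If $p$ is a determination of a curve and $|x'-x|\prec|x|$, then
$$p(x')-p(x)=(x'-x)(p'(0)+o(1)).\tag{2}$$
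The *trace* of a curve in a reduction is the set of standard parts of its rescaled points. By (2), for $r\prec|a|$ the trace of a curve in $Y(a,r)$ is a finite union of lines of direction $\operatorname{st}(a/|a|)$. Its trace in $Y(0,r)$ is the union of its tangent lines.

### 0.3 Effect of a bi-Lipschitz homeomorphism

Let $\varphi:(X,0)\to(X',0)$ be bi-Lipschitz. It maps the part of $X$ in a ball centred at $a\in X$ onto the part of $X'$ in the ball of the same kind and radius centred at $\varphi(a)$. It therefore induces a bi-Lipschitz homeomorphism $Y(a,r)\to Y'(\varphi(a),r)$, compatible with the open balls $b_u$.

**Theorem 0.1** (Fernández de Bobadilla, Fernandes and Sampaio [FFS18]). *Bi-Lipschitz homeomorphic germs of complex analytic surfaces have the same multiplicity. Complex affine algebraic surfaces that are bi-Lipschitz homeomorphic at infinity have the same degree.*

Hence $\varphi$ preserves the singular locus of $X$. The induced maps on reductions preserve smooth points, and so irreducible components. They also preserve the degree of each component and its multiplicity at each point.

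## 1. Regular balls and special balls

**Definition 1.1.** A closed ball meeting $X$ is *flat* if its reduction is a union of parallel planes. An open or closed ball meeting $X$ is *regular* if it contains no singular point of $X$, and every closed ball inside it that meets $X$ is flat. Otherwise it is *special*. A point $u$ of a reduction is regular or special according as $b_u$ is.

Flatness means that the components have degree one and are disjoint. By 0.3, all these notions are preserved by $\varphi$.

**Lemma 1.2.** *Let $u\in Y=Y(a,r)$, and let $v$ be a direction outside the tangent cone of $Y$ at $u$. Then $u$ is regular if and only if $b_u\cap\Gamma_v=\emptyset$.*

*In that case $Y$ is smooth at $u$. In a small standard polydisc around $u$, the set $(X-a)/r$ is a disjoint union of graphs in the direction $v$, all with standard part $Y$.*

We call these graphs the *sheets* at $u$.

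*Proof.* Suppose $b_u\cap\Gamma_v=\emptyset$, and rescale by $r$. The distance from $u$ to $\Gamma_v$ is then not infinitesimal. Choose a standard polydisc $U'\times U''$ centred at $u$, with $U''$ in the direction $v$, such that:

- its closure misses $\Gamma_v$;
- $Y$ misses $\overline{U'}\times\partial U''$;
- $Y$ meets the central disc of direction $v$ only at $u$.

In this polydisc $X$ is an unramified covering of $U'$, hence a union of disjoint graphs $g_i$. The differences $g_i-g_j$ have no zeros, while their standard parts vanish at the centre. By Hurwitz's theorem these standard parts vanish identically, so $Y$ is smooth at $u$. On $b_u$ the tangent planes of all the graphs are infinitely close to $T_uY$, so every closed ball in $b_u$ that meets $X$ is flat. Since $\operatorname{Sing}X\subset\Gamma_v$, the point $u$ is regular.

Conversely, suppose that $u$ is regular and that $p\in b_u\cap\Gamma_v$. Then $p$ is a smooth point and $v\in T_pX$. Write $f(p+w)=\sum_{k\ge1}f_k(w)$ as a sum of forms, with $f_1\neq0$, and put $\bar f_k=\operatorname{st}(f_k/\|f_k\|)$. The polynomial (1) at scale $s$ consists of the terms for which $\|f_k\|s^k$ has the largest order of magnitude.

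Let $1=k_0<k_1<\cdots$ be the vertices of the corresponding Newton polygon. At the scale $s_i$ of the $i$-th side, the polynomial has lowest form $\bar f_{k_{i-1}}$ and highest form $\bar f_{k_i}$, up to constants. If $s_i\prec r$, flatness says that it is a polynomial in a single linear form. By induction on $i$, the lowest form of the polynomial at scale $r$ is a power of $\bar f_1$. So the tangent cone of $Y$ at $u$ is $\operatorname{st}(T_pX)$. This plane contains $v$, a contradiction. ∎

Fix finitely many directions $v_1,\dots,v_M$ outside $C_0X$ that do not all lie on a cone of degree $\le m$, and put
$$\Gamma_*=\Gamma_{v_1}\cup\dots\cup\Gamma_{v_M}.$$
Choose the coordinate $x$ so that $\{x=0\}$ contains no tangent line of $\Gamma_*$ and is transversal to the projective curve $\mathbf P(C_0X)$.

Call a closed ball *principal* if it is of the form $B(0,r)$, or if it is a special ball $B(a,r)$ with $r\prec|a|$.

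**Lemma 1.3.**

1. *Every special ball meets $\Gamma_*$.*
2. *The reduction of a principal ball is a cone in the first case, and a cylinder of direction $\operatorname{st}(a/|a|)$ in the second. Its special points, apart from the vertex of the cone, form a finite union of rulings.*

*Proof.* For an open ball, apply Lemma 1.2 with some $v_i$ outside the relevant tangent cone, which has degree $\le m$. If a closed ball $B(a,r)$ is special, so is $b(a,r')$ for every $r'\succ r$. Hence $\operatorname{dist}(a,\Gamma_*)\lesssim r$. This proves 1.

For a principal ball of the second kind, we may now take the centre to be $P=(\xi,p(\xi))$, where $p$ is a determination of $\Gamma_*$. Expand
$$f(x,p(x)+w)=\sum_\alpha c_\alpha(x)w^\alpha\qquad(w\in\mathbf C^2),$$
and let $\gamma_\alpha x^{e_\alpha}$ be the leading term of $c_\alpha$. Since $f(0,\cdot)$ has order $m$, only the terms with $|\alpha|\le m$ matter. On the ball we have $c_\alpha(x)=\gamma_\alpha\xi^{e_\alpha}(1+o(1))$. By (2), the reduction is the cylinder of direction $(1,p'(0))$ over the plane curve defined by the dominant terms of
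$$\sum_\alpha\gamma_\alpha\,\xi^{e_\alpha}r^{|\alpha|}w^\alpha .\tag{3}$$

In both cases, the tangent cone of the reduction is constant along a ruling, away from the vertex. Choose $v_i$ outside it. By 0.2 the trace of $\Gamma_{v_i}$ is a union of rulings, so Lemma 1.2 shows that the points of our ruling are all special or all regular. By 1, the special rulings lie in the trace of $\Gamma_*$, so there are finitely many. ∎

The *section* $Z$ of a principal ball is the intersection of its reduction with $\{x=1\}$ in the conical case, and with $\{x=0\}$ in the cylindrical case. Let $F\subset Z$ be the finite set cut out by the trace of $\Gamma_*$. It contains the special points of $Z$, and in particular its singular points.

Formula (3) has two further consequences.

**(a)** If $r\approx|\xi|^q$ with $q$ rational, the pair $(Z,F)$ depends only on $(p,q)$, up to homothety. Indeed $e_\alpha+q|\alpha|$ is constant on the dominant terms, and the points of $F$ are given by leading coefficients of differences of determinations.

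**(b)** There are finitely many rational *critical exponents* $q$ at which terms of different degrees dominate together in (3). Suppose $r\prec s\prec|\xi|$, and no critical exponent satisfies $r\prec|\xi|^q\lesssim s$. Then the polynomial at scale $s$ is the highest form of the polynomial at scale $r$, up to a constant.

Below, an *isometry* between finite sets is a bijection that preserves the orders of magnitude of distances.

**Lemma 1.4.** *At a regular point $u$, the distance from a point of one sheet to another sheet has a constant order of magnitude. The sheets thus form a finite ultrametric space $S(u)$, whose isometry class is preserved by $\varphi$. In the reduction of a principal ball, this class depends only on the irreducible component containing $u$.*

*Proof.* The graphs have bounded slope, so the distance in question has the order of magnitude of $r|g_i-g_j|$, whatever admissible direction $v$ is used. Take $v\notin C_0X$. Let $\zeta_1,\dots,\zeta_m$ be the roots of the Weierstrass polynomial of $f$ in this direction. Then $h=r(g_i-g_j)$ is a root of
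$$\prod_{k\ne l}(T-\zeta_k+\zeta_l),$$
whose coefficients are convergent series in two variables.

Apply (1) to the non-zero coefficients. There is an algebraic curve $E$ such that each of them has a fixed order of magnitude at the points whose standard part lies in $U'\setminus E$. At these points $|h|$ can have only finitely many orders of magnitude. It has just one: $U'\setminus E$ is connected, and a positive continuous function passing between two orders of magnitude takes infinitely many intermediate ones.

Every point of a smaller bidisc is the centre of a small disc whose boundary has standard part in $U'\setminus E$. The maximum principle for $h$ and $1/h$ then gives the same order of magnitude everywhere on that bidisc.

Two points of $X\cap b_u$ lie on the same sheet exactly when an internal path joins them in $X\cap b_u$. So $\varphi$ induces an isometry on the sheets. Finally, $S(u)$ is locally constant in $u$, and by Lemma 1.3 the regular points of an irreducible component form a connected set. ∎

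## 2. Generic projections and their points of tangency

Let $v$ be a direction in the plane $\{x=0\}$. A *point of tangency* of a section $Z$ is a smooth point at which $v$ is tangent to $Z$. Consider the section of the tangent cone and the sections in (a). Up to homothety, these form a countable family of pairs $(Z,F)$. We call $v$ *good* if, for each of them:

- **(G1)** $v$ is not an asymptotic direction of $Z$;
- **(G2)** $v$ is not in the tangent cone of $Z$ at a point of $F$, and no point of tangency is a flex;
- **(G3)** distinct points of $F\cup\{\text{points of tangency}\}$ lie on distinct lines of direction $v$.

A plane curve has finitely many flex tangents, bitangents, and tangents through a given point. So each pair excludes finitely many directions, and all but countably many $v$ are good. In particular, every non-empty Zariski open set of linear coordinate systems contains one with $x$ as in Section 1 and with a good $z$-axis. Fix such a system $(x,y,z)$, so that $v=\partial_z$.

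The points of $\mathbf P(C_0X)$ on $\{x=0\}$ are regular, and $v$ is not tangent there. By Lemma 1.2, the curve $\Gamma_v$ has no tangent line in $\{x=0\}$.

Let $\beta$ be an open ball of radius $\lesssim|a|$ or a closed ball of radius $\prec|a|$, centred at a point $a$ with $|x(a)|\approx|a|$. Put
$$G(\beta)=\Gamma_v\cap\beta\cap\{x=x(a)\}.$$
The distance between two points of $G(\beta)$ has the order of magnitude of $|a|^q$, where $q$ is the contact of the corresponding determinations. By (2), the set $G(\beta)$ is non-empty if $\Gamma_v$ meets $\beta$, and its isometry class does not depend on the centre. Likewise, the isometry class of $G(b_u)$ does not change when $u$ moves along a ruling of a principal ball, away from the vertex.

In the next two lemmas, $Z$ is one of the sections above.

**Lemma 2.1.** *If $u\in Z$ is a point of tangency, then $G(b_u)$ is isometric to $S(u)$, and $y$ is an isometry from $G(b_u)$ onto its image.*

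*Proof.* By (G2) we have $u\notin F$, so $u$ is regular. Rescale and fix $x$. By Lemma 1.2 the sheets are graphs $y=g_i(z)$ with a common standard part $g$, and by (G2) we have $g'=0$ and $g''\ne0$ at $u$. So $g_i'$ has exactly one zero $z_i$ infinitely close to $z(u)$. The set $G(b_u)$ consists of the points $(g_i(z_i),z_i)$.

Let $\rho\prec1$ be the order of magnitude of $g_i-g_j$. By Lemma 1.4 and Cauchy's inequality, $|g_i'-g_j'|\lesssim\rho$. Hence $|z_i-z_j|\lesssim\rho$, and
$$g_i(z_i)-g_j(z_j)=(g_i-g_j)(z_i)+O(\rho^2).$$
The right-hand side has order of magnitude $\rho$. ∎

**Lemma 2.2.** *The number of points of tangency on an irreducible component $Z_1$ of $Z$ is determined by the bi-Lipschitz type of the corresponding cylinder or pointed cone $Y_1$.*

*Proof.* By (G1), the function $y$ is finite of degree $\deg Z_1$ on the normalization of $Z_1$. By (G2), it has simple ramification at the points of tangency, ramification index equal to the multiplicity on each branch at a singular point, and no other ramification. The Riemann–Hurwitz formula gives the number of points of tangency as
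$$\deg Z_1-\chi(\operatorname{Reg}Z_1)-\sum_{u\in\operatorname{Sing}Z_1}\operatorname{mult}_uZ_1.$$
The first and last terms are invariants by Theorem 0.1, since the singular points of $Z_1$ correspond to the singular rulings of $Y_1$.

If $Y_1$ is a cylinder, $\operatorname{Reg}Y_1$ is homotopy equivalent to $\operatorname{Reg}Z_1$. If $Y_1$ is the cone over a projective curve $V_1$, then
$$\chi(\operatorname{Reg}Z_1)=\chi(\operatorname{Reg}V_1)-\deg V_1.$$
For smooth $V_1$, this is determined by the degree. For singular $V_1$, the space $\operatorname{Reg}Y_1$ is homeomorphic to $\operatorname{Reg}V_1\times\mathbf C^*$, so $\chi(\operatorname{Reg}V_1)=2-b_1(\operatorname{Reg}Y_1)$. ∎

## 3. Lipschitz invariance of the discriminant

**Theorem 3.1.** *Let $(X,0)$ and $(X',0)$ be reduced surface germs in $\mathbf C^3$, with arbitrary singularities, that are bi-Lipschitz homeomorphic. Then, for generic linear projections to $\mathbf C^2$:*

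1. *the reduced discriminant curves $\Delta$ and $\Delta'$ have the same embedded topological type;*
2. *the discriminants $D$ and $D'$ have the same order at the origin.*

*Proof.* By Theorem 0.1 the germs have the same multiplicity $m$, and we may assume $m\ge2$. The invariants in the statement are constant on a Zariski open set of projections, so we may compute them in the coordinates of Section 2. We choose these separately for $X$ and $X'$, and primes denote the objects attached to $X'$.

Choose rational numbers $1=q_0<q_1<\dots<q_k$ that include, for both germs, the critical exponents greater than $1$ and all contacts between distinct determinations of $\Gamma_*\cup\Gamma_v$. Fix a scale $\tau$ and put $r_i=\tau^{q_i}$.

**Lemma 3.2.** *Let $b=b(a,r_i)$ be a special ball with $a\in X$ and $|a|\approx\tau$, and let $b'=b(\varphi(a),r_i)$. Then $G(b)$ and $G'(b')$ are isometric, and $y$ is an isometry from $G(b)$ onto its image.*

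*Proof of Lemma 3.2.* The ball $b$ is of the form $b_u$ for a special point $u$ in the reduction of a principal ball of radius $r_i$. By (G2) and Lemma 1.2, the set $G(b)$ is non-empty. The same holds for $G'(b')$.

We use descending induction on $i$. For $i=k$, no two distinct determinations have contact greater than $q_k$, so both sets have one point.

Let $i<k$. We first find a point $P\in\Gamma_*\cap b$ such that $B=B(P,r_{i+1})$ is special. If $b$ contains a singular point, take that point. Otherwise $b$ contains a non-flat closed ball of some radius $s\prec r_i$. By Lemma 1.3 this ball has a centre $P\in\Gamma_*$.

- If $s\lesssim r_{i+1}$, then $B$ contains the non-flat ball.
- If $r_{i+1}\prec s$, then by (b) the polynomial at scale $s$ is the highest form of the polynomial at scale $r_{i+1}$. So $B$ is not flat either.

No contact lies strictly between $q_i$ and $q_{i+1}$, so $G(b)=G(B)$ when both are computed with centre $P$. The ball $B'=B(\varphi(P),r_{i+1})$ is special and lies in $b'$. It has a centre on $\Gamma'_*$, and with this centre $G'(b')=G'(B')$.

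Let $Z$ be the section of $B$. By Lemma 1.2,
$$G(B)=\bigsqcup_{u\in Z\text{ special}}G(b_u)\ \sqcup\bigsqcup_{u\in Z\text{ of tangency}}G(b_u).\tag{4}$$
Points in different terms of (4) are at distance $\approx r_{i+1}$. By (G3), so are their $y$-coordinates. Within each term $y$ is an isometry, by the induction hypothesis or by Lemma 2.1. Hence $y$ is an isometry on $G(B)$.

It remains to match the terms of (4) with those for $B'$. The map induced by $\varphi$ on the reductions preserves special points. It therefore matches the special rulings, which are the connected components of the special locus. By the induction hypothesis, the corresponding terms of the first union are isometric.

The same map matches the irreducible components. Corresponding components have equally many points of tangency, by Lemma 2.2. The terms attached to all these points are isometric to one another, by Lemmas 2.1 and 1.4. This matches the second unions and proves Lemma 3.2. ∎

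Now apply the decomposition (4) to $B(0,\tau)$ and the set $G=\Gamma_v\cap\{x=\tau\}$. The map induced on the tangent cones fixes the vertex, so it again matches the special rulings and the irreducible components. By Lemma 3.2 with $i=0$, and the same argument as above, $G$ is isometric to $G'$. Moreover $y$ is an isometry on $G$, and by symmetry the same holds for $G'$.

The $y$-components of the determinations of $\Gamma_v$ are the Puiseux roots of $\Delta$. We have thus obtained a contact-preserving bijection between the roots of $\Delta$ and those of $\Delta'$. These contacts determine the embedded topological type of a plane curve ([NP14]; see also [NP12, §4]). This proves 1.

For 2, take a generic $c\in\mathbf C$, and let $\zeta_1,\dots,\zeta_m$ be the roots in $z$ of $f(\tau,c\tau,z)$. Then
$$\tau^{\operatorname{ord}D}\approx\prod_{i\ne j}|\zeta_i-\zeta_j|.$$
The line $\{x=1,\ y=c\}$ meets each component $Y_1$ of $C_0X$ transversally, at $\deg Y_1$ regular points. The roots with a given value of $\operatorname{st}(\zeta_i/\tau)$ lie one on each sheet at the corresponding point. All other differences are $\approx\tau$. So the order of magnitude of the product is determined by the degrees of the components and their spaces of sheets. These are preserved by $\varphi$. ∎

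## 4. Lipschitz equisingularity and Zariski equisingularity

Let $X_t=\{f_t=0\}$, $t\in(\mathbf C^l,0)$, be an analytic family of surface germs in $(\mathbf C^3,0)$, with each $f_t$ reduced and $f_t(0)=0$. It is *generically Zariski equisingular* if, after a generic linear change of coordinates, the reduced discriminant of the projection $(x,y,z,t)\mapsto(x,y,t)$ is an equisingular family of plane curves.

We use two theorems of Parusiński and Păunescu.

**First** ([PP26]), the family is generically Zariski equisingular if and only if the *multiplicity sequence* of $X_t$ is constant. In generic linear coordinates, this sequence is
$$\operatorname{mult}^*X=\Big(m,\ \operatorname{ord}D,\ \operatorname{ord}D-e+1,\ \sum_{j\ne k}\operatorname{ord}(y_j-y_k)\Big),$$
where $y_1,\dots,y_e$ are the distinct Puiseux roots of $D$. The last two entries are the index and the order of the first non-zero generalized discriminant of $D$.

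**Second** ([PP23, Theorem 2.1]), a generically Zariski equisingular family is trivialized by an ambient bi-Lipschitz homeomorphism that commutes with the projection to $\mathbf C^l$ and preserves $\{0\}\times\mathbf C^l$.

**Theorem 4.1.** *The multiplicity sequence of a reduced surface germ in $\mathbf C^3$ is a bi-Lipschitz invariant. For a family as above, with arbitrary singularities, the following properties are equivalent:*

1. *the germs $(X_t,0)$ are pairwise bi-Lipschitz homeomorphic;*
2. *the family is generically Zariski equisingular;*
3. *the family is ambiently bi-Lipschitz trivial along $\{0\}\times\mathbf C^l$.*

*Proof.* By Theorems 0.1 and 3.1, each entry of $\operatorname{mult}^*$ is a bi-Lipschitz invariant. So 1 implies 2 by [PP26]. Next, 2 implies 3 by [PP23], and 3 clearly implies 1. ∎

Property 1 requires no continuity in $t$ and no uniform Lipschitz constant.

**Remark 4.2.** One may try to define equisingularity in higher embedding dimension by first projecting generically to a hypersurface. Theorem 4.1 then fails.

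Let $X_t\subset\mathbf C^4$ be the union of the graphs over the $(x,y)$-plane of
$$(0,0),\qquad(x^2,y^2),\qquad(2x^2,(2+t)y^2).$$
The distance from a point of one graph to another graph is comparable to $|x|^2+|y|^2$. So the function equal to $y^2$ on the third graph and to $0$ on the others is Lipschitz on $X_0$, and the family is bi-Lipschitz trivial.

A generic projection to $\mathbf C^3$ gives three smooth surfaces with a common tangent plane. Their pairwise intersections have tangent cones
$$\alpha x^2+\beta y^2=0,\qquad 2\alpha x^2+(2+t)\beta y^2=0,\qquad \alpha x^2+(1+t)\beta y^2=0,$$
with $\alpha\beta\neq0$. The generic discriminant therefore has two tangent lines for $t=0$ and six for small $t\ne0$.

## 5. Absolute and relative equisaturation

Let $\mathcal X\subset(\mathbf C^3\times T,0)$ be a family of surfaces over $T=(\mathbf C,0)$. Following [PT69], it is *equisaturated* if its Lipschitz saturation is a product $\widetilde X_0\times T$ over $T$. Such a family is bi-Lipschitz trivial [PT69, §6], so by Theorem 4.1 its generic discriminant is topologically trivial.

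Consider a *corank one parametrization* $\mathcal X\to S$, that is, a finite map given by three functions $(\zeta_1,\zeta_2,t)$ belonging to a coordinate system of $\mathbf C^3\times T$. Generic parametrizations are of this kind. By a theorem of Zariski ([Zar68]; see [PT69, §6]), $\mathcal X$ is equisaturated *relative to $S$* if and only if its ramification locus $\Sigma\subset S$ is *analytically* trivial: $(S,\Sigma)\cong(S_0,\Sigma_0)\times T$ over $T$.

Question 4 of [PT69] asks whether an equisaturated family is relatively equisaturated for some generic parametrization. A footnote added there in 2020 expects a positive answer.

Let $P$ and $Q$ be general forms of degrees $16$ and $12$ in $x=(x_1,x_2,x_3)$. Give a new variable $w$ the degree $4$, and put
$$R=\mathbf C[x,w]/(w^3-Q,\ w^4-P),\qquad W=\operatorname{Spec}R.$$
By Bertini's theorem, $W$ is a complete intersection with an isolated singularity, hence normal. It is the normalization of the cone $X_0=\{P^3=Q^4\}$, and $W\to X_0$ is bijective, with $w=P/Q$. Let $M=\operatorname{diag}(1,2,3)$, and let $\mathcal X$ be the image of the germ
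$$\Phi:W\times T\to\mathbf C^3\times T,\qquad\Phi(x,w,t)=(x+t\,w^5Mx,\ t).$$

**Theorem 5.1.** *The family $\mathcal X$ is equisaturated. It is not equisaturated relative to any corank one parametrization, generic or not.*

Let $A\subset R$ be the image of $\mathbf C[x]$. Put $\Lambda=\mathbf C[x]/(P,Q)$; this is the homogeneous coordinate ring of $192$ distinct points of $\mathbf P^2$. We need two lemmas.

**Lemma 5.2.** *Every homogeneous derivation of $R$ of degree $j\le20$ is of the form $b_jE$, where $b_j\in R_j$ and $E$ is the Euler derivation.*

*Proof.* The curve $C=\operatorname{Proj}R$ is smooth and avoids the singular point of $\mathbf P(1,1,1,4)$. With $L=\mathcal O_C(1)$, adjunction gives $K_C=L^{12+16-7}=L^{21}$. A derivation of degree $j$ projects to a section of $T_C\otimes L^j=L^{j-21}$, which must vanish for $j\le20$. So the derivation is a multiple of $E$ on $W\setminus\{0\}$, and the coefficient extends to $W$ by normality. ∎

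**Lemma 5.3.** *For the filtration by powers of $w$, the graded module of $R/A$ is $\Lambda w\oplus\Lambda w^2\oplus\Lambda w^5$.*

*Proof.* Since $w$ is not a zero divisor and $R/wR=\Lambda$, we have $\operatorname{gr}R=\Lambda[w]$. Filter $A$ by the ideals $I_n$ generated by the monomials $Q^iP^j=w^{3i+4j}$ with $3i+4j\ge n$.

If $n\in\{1,2,5\}$, then $I_n=I_{n+1}$. For any other $n$, an element of $I_n$ equals $c\,w^n$ modulo $I_{n+1}$, for some $c\in\mathbf C[x]$. Either $c\in(P,Q)$ and the element lies in $I_{n+1}$, or its initial form in $\operatorname{gr}R$ is $c\,w^n$. Hence $\operatorname{gr}A=\Lambda[w^3,w^4]$. ∎

*Proof of Theorem 5.1.* On the disc $|\lambda|\le1$, the polynomials $1-\lambda^3$ and $1-\lambda^4$ have only the simple zero $\lambda=1$ in common. So $|1-\lambda^5|\le K(|1-\lambda^3|+|1-\lambda^4|)$ for some constant $K$. For $|w'|\le|w|\le1$, taking $\lambda=w'/w$ gives
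$$|w^5-w'^5|\le K\big(|w^3-w'^3|+|w^4-w'^4|\big).$$
As $w^3=Q$ and $w^4=P$, the function $w^5$ is Lipschitz on $X_0$.

The term $t\,w^5Mx$ therefore has a small Lipschitz constant near the origin. So $\Phi$ induces a bi-Lipschitz homeomorphism $X_0\times T\to\mathcal X$. Both spaces have normalization $W\times T$, and they have the same Lipschitz fractions. By Cauchy's inequalities, the Taylor coefficients in $t$ of a Lipschitz fraction on $X_0\times T$ are Lipschitz fractions on $X_0$. Thus $\widetilde{\mathcal X}=\widetilde X_0\times T$.

Suppose now that some corank one parametrization has an analytically trivial ramification locus. Choose coordinates $(\zeta_1,\zeta_2,t)$ on $S$ in which $\Sigma$ has an equation independent of $t$. The vector field $\partial/\partial t$ is then tangent to $\Sigma$, and it lifts to the normalization $W\times T$. Indeed, in codimension one the covering has the form $s\mapsto s^k$ transversally to $\Sigma$, and the lift extends by normality.

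The lift annihilates $\zeta_1$ and $\zeta_2$. At $t=0$ it has the form $\partial/\partial t+\theta$, where $\theta$ is a derivation of the local ring of $W$. Put $\eta_i=\zeta_i(\cdot,0)$. The linear parts $\ell_1,\ell_2$ of $\eta_1,\eta_2$ are independent, and
$$\theta(\eta_i)+w^5\,d\eta_i(Mx)+\frac{\partial\zeta_i}{\partial t}(x,0)=0\qquad(i=1,2).$$
By Lemma 5.2, $\theta=bE$ modulo derivations of degree $\ge21$, where $b=\sum_{j\le20}b_j$. Consequently
$$b\cdot E\eta_i+w^5\,\ell_i(Mx)=0\quad\text{in }R/A,\text{ in degrees }\le21.\tag{5}$$
Here $E\eta_i$ is a series in $x$ with linear part $\ell_i$.

Suppose some $b_j$ is non-zero in $R/A$, and take the least such $j$. By Lemma 5.3 its initial form is $c\,w^n$, where $n\in\{1,2,5\}$ and $c\in\Lambda$ is non-zero, of degree $j-4n\le16$.

If $j<20$ or $n<5$, the part of degree $j+1$ of (5) gives $\ell_1c=\ell_2c=0$ in $\Lambda$. Then $c$ vanishes at all but at most one of the $192$ points. By the Cayley–Bacharach theorem, a form of degree $\le12+16-3$ with this property vanishes at all of them. So $c=0$, a contradiction.

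Hence in all cases $b=\beta w^5$ in $R/A$, for some $\beta\in\mathbf C$. The part of degree $21$ of (5) now reads
$$\beta\,\ell_i+\ell_i\circ M=0\qquad(i=1,2)$$
in the degree one part of $\Lambda$, that is, as linear forms. So the transpose of $M$ has an eigenspace of dimension at least two. This is impossible, since the eigenvalues of $M$ are distinct. ∎

## Speculation on equisingularity

For families of surfaces in $\mathbf C^3$, the notions discussed in [PT69] now fall into a single chain:
$$\text{generic relative equisaturation}\ \Longrightarrow\ \text{equisaturation}\ \Longrightarrow\ \text{Lipschitz triviality}\iff\text{generic Zariski equisingularity}.$$
The first implication is strict by Theorem 5.1. The second is strict because equisaturation of normal surfaces means analytic triviality, which fails for non-isotrivial families of cones over smooth plane curves. The two equivalent conditions on the right have both properties requested in [PT69]: they imply topological triviality, and they hold on a dense Zariski open set of parameters.

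The proof of Theorem 3.1 works because the reductions it meets are cones and cylinders over curves, whose degree and class can be read from the metric. In dimension three and above one meets cones of higher dimension, and the degree of such a cone is in general not a bi-Lipschitz invariant [BFSV20].

**Question.** Which invariants of the generic discriminant of a hypersurface of dimension at least three are determined by its Lipschitz geometry?
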